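\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Solution of the Finite-Temperature Aging Dynamics of Long Range
Spherical Spin Glasses with Several Species}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a quench of the pure spherical spin glass with any number of
species, of arbitrary sizes, degrees and mobilities. For every positive
temperature up to the dynamical transition we obtain the asymptotic energy
and the plateau of each correlation in closed form, and we prove weak
ergodicity breaking. The species do not age at the same pace, but they are
locked: their correlations are explicit powers of a single function, with
exponents that depend neither on the temperature nor on the mobilities.
No aging ansatz is made. The proofs rest on an exact sum rule for the overlap
of two copies of the system.
\end{abstract}

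Cugliandolo and Kurchan \cite{CK} found that the spherical $p$-spin model ages
at the threshold of its free-energy landscape. They assumed a separation into
time sectors and, in the slow sector, a response proportional to the derivative
of the correlation. Their dynamical equations were later established rigorously
\cite{BDG} and analysed at sufficiently high temperature \cite{DGM}.
Sellke \cite{Se} proved the prediction for the energy in the limit
$T\to0$. He observed that his argument extends to several species, where the
limit is the algorithmic threshold computed in ref.~\cite{HS}.

Beyond the original model, the long-time solutions of mixed \cite{FFR,LCLR} and
coupled \cite{CC} systems rely on an ansatz or on numerical integration. We know of no
solution at finite temperature, even a heuristic one, for a pure model whose
species are inequivalent. There one must determine several plateaus and
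several slow functions, and it is not evident that they are related.

Our purpose is to solve this class of models. Species $a=1,\dots,r$ has
$N_a=n_aN$ spins, with $\sum_a n_a=1$. It enters the Hamiltonian with degree
$p_a\ge1$, where $\sum_ap_a\ge3$, and has mobility $\Gamma_a>0$. The original model is
$r=1$; what is new here concerns $r\ge2$. Let
\[
C_a(t,t')=\frac1{N_a}\sum_{i\in a}\overline{\langle s_i(t)s_i(t')\rangle},
\qquad
G_a(t,t')=\frac1{N_a}\sum_{i\in a}
\frac{\delta\overline{\langle s_i(t)\rangle}}{\delta h_i(t')},
\]
with $N\to\infty$ taken first. The constants $\nu_a$, $x^*$, $q_a^*$ and $T_d$ are given
in eqs.~(\ref{nu})--(\ref{Td}). For all $0<T\le T_d$ we prove the following.

{\it i.} The energy per spin converges to
\[
{\cal E}_\infty=-\frac\beta2\Big[1-(1-x^*)\prod_a(q_a^*)^{p_a}\Big].
\]
At fixed $\tau$, $C_a(t+\tau,t)\to c_a(\tau)$ and $G_a(t+\tau,t)\to-c_a'(\tau)$.
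The function $c_a$ decreases to $q_a^*>0$.

{\it ii.} For every fixed $t'$, $C_a(t,t')\to0$ as $t\to\infty$. In particular all the
magnetizations $C_a(t,0)$ vanish asymptotically.

{\it iii.} As $t-t'\to\infty$, uniformly in $t'$ and for all $a,b$,
\[
\big[C_a(t,t')/q_a^*\big]^{1/\nu_a}-\big[C_b(t,t')/q_b^*\big]^{1/\nu_b}\to0 .
\]
Thus the whole decay from the plateau to zero follows the curve
$C_a=q_a^*\lambda^{\nu_a}$, $0\le\lambda\le1$.

{\it iv.} All species have the same integrated fluctuation-dissipation ratio in the slow
regime. With the weight $\xi_a$ of eq.~(\ref{xi}), and with the last integral taken along that curve,
\[
\lim_{\tau\to\infty}\lim_{t\to\infty}\int_0^{t-\tau}du\,\xi_a(C(t,u))\,G_a(t,u)
=x^*\int_0^{q_a^*}\xi_a(C)\,dC_a .
\]

Each species lives on its own sphere, $\sum_{i\in a}s_i^2=N_a$. The Hamiltonian is a centred Gaussian
polynomial with
\[
\overline{H(s)H(s')}=\frac N2\prod_a\Big(\frac{s_a\cdot s_a'}{N_a}\Big)^{p_a}.
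\]
Starting from a uniformly random configuration, the spins evolve by
\[
\Gamma_a^{-1}\partial_ts_i=-\beta\,\partial_iH-z_a(t)s_i+h_i(t)+\zeta_i(t),\qquad i\in a,
\]
where $\zeta_i$ is white noise of variance $2/\Gamma_a$ and $h$ is used only to define $G$. We write
$C=(C_1,\dots,C_r)$, and similarly for other vectors, and set
\begin{equation}
\xi(q)=\frac{\beta^2}2\prod_aq_a^{p_a},\qquad
\xi_a=\frac1{n_a}\frac{\partial\xi}{\partial q_a},\qquad
\xi_{ab}=\frac{\partial\xi_a}{\partial q_b}.
\label{xi}
\end{equation}
The usual functional method gives, for $t>t'$,
\begin{align}
(\Gamma_a^{-1}\partial_t+z_a)\,C_a(t,t')&=\int_0^t\!du\,\Sigma_a(t,u)C_a(u,t')
+\int_0^{t'}\!du\,\xi_a(C(t,u))G_a(t',u),\label{eqC}\\
(\Gamma_a^{-1}\partial_t+z_a)\,G_a(t,t')&=\int_{t'}^t\!du\,\Sigma_a(t,u)G_a(u,t').\label{eqG}
\end{align}
Here $\Sigma_a=\sum_b\xi_{ab}(C)G_b$, $C_a(t,t)=1$ and $G_a(t,t^-)=\Gamma_a$. Since $\xi$ is a monomial,
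all the multipliers are fixed by the energy ${\cal E}$:
\[
z_a=1+\frac{p_a}{n_a}E,\qquad
E(t)\equiv-\beta{\cal E}(t)=\sum_an_a\int_0^tdu\,\xi_a(C(t,u))G_a(t,u).
\]
As in ref.~\cite{CK}, our starting point is that these equations describe the limit $N\to\infty$
at finite times. For $r=1$ this is a theorem \cite{BDG,Se}. We do not rederive it for $r\ge2$,
and we make no further assumption.

Eqs.~(\ref{eqC})--(\ref{eqG}) describe a single spin driven by a Gaussian force of covariance
$2\Gamma_a^{-1}\delta+\xi_a(C)$. Solving for that spin gives
\begin{equation}
C_a(t,t')=\int_{-1}^\infty d\sigma\,j_a(t,\sigma)j_a(t',\sigma)
+\big[G_a\,\xi_a(C)\,G_a^T\big](t,t').
\label{rep}
\end{equation}
The bracket is a product of integral operators. The sources are
$j_a=(2/\Gamma_a)^{1/2}G_a(t,\sigma)$ for $\sigma\ge0$, representing the noise, and
$j_a=G_a(t,0)/\Gamma_a$ for $-1\le\sigma<0$, representing the initial condition.

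For given $z$, eqs.~(\ref{eqG})--(\ref{rep}) form a Volterra system whose iteration preserves
positivity. Hence $0\le C_a\le1$ and $G_a\ge\Gamma_a\exp(-\Gamma_a\int_{t'}^tz_a)>0$.
Pointwise products of positive semidefinite kernels are positive semidefinite. The Cauchy--Schwarz
inequality in (\ref{rep}) therefore gives $0\le E\le\sum_an_a\xi_a(1)^{1/2}$.

\vspace{0.5cm}

Before studying the dynamics we collect the constants that characterize the threshold.
Define $L>0$ and $\nu_a\in(0,1/2)$ by
\begin{equation}
n_a(1-2\nu_a)^2=L^2p_a\nu_a(1-\nu_a),\qquad\sum_ap_a\nu_a=1 .
\label{nu}
\end{equation}
The first equation makes $\nu_a$ decrease from $1/2$ to $0$ as $L$ grows. The solution therefore exists and is
unique. Put
\[
k_a=\frac{Lp_a\nu_a(1-\nu_a)}{1-2\nu_a},\qquad K=\sum_ak_a .
\]
These numbers come from the zero-temperature problem. Huang and Sellke \cite{HS} showed that the best
Lipschitz algorithm reaches the energy $-\sqrt2K$ by growing the squared radii of the species as powers
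$\nu_a$ of one parameter. They also identified this energy with the threshold of the landscape \cite{McK}.
Our proofs do not use those results.

The temperature enters through the equations
\begin{equation}
q_a(x)=\frac{1-2\nu_a}{1-2\nu_a+x\nu_a},\qquad x^2\,\xi(q(x))=L^2 .
\label{thr}
\end{equation}
For $x\le1$, the derivative of $\ln[x^2\xi(q(x))]$ with respect to $\ln x$ is at least
$2-\sum_ap_a\nu_a/(1-\nu_a)>0$. Thus (\ref{thr}) has exactly one root $x^*\in(0,1]$ when $T\le T_d$, where
\begin{equation}
T_d^2=\frac1{2L^2}\prod_a\Big(\frac{1-2\nu_a}{1-\nu_a}\Big)^{p_a}.
\label{Td}
\end{equation}
We set $q^*=q(x^*)$ and $w^*=\xi(q^*)^{1/2}=L/x^*$. For $r=1$ one has $\nu=1/p$ and
$x=(p-2)(1-q)/q$, and (\ref{thr}) is the threshold condition of ref.~\cite{CK}.

\vspace{0.5cm}

We now take up the dynamics, starting with bounded time differences. Here we use the
entropy-production argument of Cugliandolo, Dean and Kurchan \cite{CDK}.

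At finite $N$, let $\varphi$ be $\beta H$ plus the logarithm of the density of $s(t)$ with respect to the
uniform measure. Gradients are taken along the spheres. The free energy
$\overline{\langle\varphi\rangle}/N$ starts at zero and decreases at the rate
\[
{\cal I}(t)=\frac1N\sum_a\Gamma_a\overline{\langle|\nabla_a\varphi|^2\rangle}.
\]
The disorder averages of $\max|H|/N$ and $\max|\nabla H|^2/N$ are bounded in $N$, by the standard
bound on the norm of a Gaussian tensor. So the free energy is bounded below, and
$\int_0^\infty{\cal I}\,dt$ is bounded uniformly in $N$.

Let $F_a$ be the mean of $s_a(t)$ conditioned on $s(t')$. Integration by parts gives
\[
\partial_{t'}C_a-G_a=-\frac{\Gamma_a}{N_a}\overline{\langle F_a\cdot\nabla_a\varphi\rangle}_{t'},
\qquad
\partial_t{\cal E}=-\frac1N\sum_a\Gamma_a\overline{\langle\nabla_aH\cdot\nabla_a\varphi\rangle}.
\]
Both are at most a constant times ${\cal I}^{1/2}$ in absolute value. Along a subsequence of $N$, the measures
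${\cal I}\,dt$ converge to a finite measure, whose tail tends to zero. Consequently
\begin{equation}
C_a(t,t')+\int_{t'}^tdu\,G_a(t,u)\to1,\qquad E(t)-E(t')\to0
\label{fdt}
\end{equation}
as $t'\to\infty$, uniformly for bounded $t-t'$.

On any strip of bounded $t-t'$, $G$ is majorized by the solution of an equation
$g'={\rm const}\cdot g*g$, which is an entire function. By (\ref{eqG}) and its adjoint, $G$ is also uniformly Lipschitz
there. Every sequence of times tending to infinity thus has a subsequence along which $E$ and the shifted
$G$ converge.

By (\ref{fdt}), the limit obeys (\ref{eqG}) with constant $z$ and with $C=1-\int G$.
This is a closed, translation invariant Volterra system. Its unique solution therefore depends only on the
time difference. Call it $g_a(\tau)=-c_a'(\tau)>0$. Then
$\Sigma_a(\tau)=-\frac{d}{d\tau}\xi_a(c(\tau))\ge0$, and integrating (\ref{eqG}) gives
\begin{equation}
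\Gamma_a^{-1}g_a(\tau)=1-z_a[1-c_a(\tau)]+\int_0^\tau du\,\Sigma_a(u)\,[1-c_a(\tau-u)].
\label{mct}
\end{equation}
Each $c_a$ decreases to some $q_a\ge0$. Let $e=E-\xi(1)$, with $E$ the limiting value along the subsequence.
Letting $\tau\to\infty$ in (\ref{mct}),
\begin{equation}
(1-q_a)\Big[1+\frac{p_a}{n_a}e+\xi_a(q)\Big]=1 .
\label{plat}
\end{equation}
These are $r$ equations for $r+1$ unknowns. In ref.~\cite{CK} the missing equation is supplied by the ansatz
for the slow sector. We obtain it from a sum rule.

\vspace{0.5cm}

Consider two copies with the same couplings that share their noise up to time $\sigma$ \cite{clones}.
Their overlap obeys
\begin{equation}
Q_a^\sigma(t,t')=\int_{-1}^\sigma d\sigma'\,j_a(t,\sigma')j_a(t',\sigma')
+\big[G_a\,\xi_a(Q^\sigma)\,G_a^T\big](t,t').
\label{clone}
\end{equation}
We take this equation as the definition of $Q^\sigma$. Iteration from zero converges to its unique solution, which is
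positive semidefinite and satisfies $0\le Q_a^\sigma\le C_a$. It vanishes for $\sigma\le-1$, and it
equals $C_a(t,t')$ for $\sigma\ge\min(t,t')$.

Denoting $\partial_\sigma$ by a dot,
\[
\dot Q_a=j_aj_a^T+G_a\kappa_aG_a^T,\qquad
\kappa_a\equiv\partial_\sigma\xi_a(Q^\sigma)=\sum_b\xi_{ab}(Q^\sigma)\dot Q_b .
\]
Iterating this linear equation shows that $\dot Q_a$ and $\kappa_a$ are nonnegative and positive semidefinite.
They vanish if either time is less than $\sigma$. For each $\sigma$ we may thus choose vectors $\psi_a(u)$
in a Hilbert space with $\psi_a(u)\cdot\psi_a(u')=\kappa_a(u,u')$. Adding one orthogonal coordinate, put
\[
U_a(t)=\Big(j_a(t,\sigma),\ \int_0^tdu\,G_a(t,u)\psi_a(u)\Big),
\qquad U_a(t)\cdot U_a(t')=\dot Q_a(t,t').
\]

Now fix $t$ and define, as functions of $\sigma>-1$,
\begin{gather*}
\Phi_a=Q_a^\sigma(t,t)>0,\qquad w=\xi(\Phi)^{1/2},\qquad
y_a=\dot\Phi_a/\Phi_a,\qquad Y=\sum_ap_ay_a=2\dot w/w,\\
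W_a=n_a\int_0^tdu\,\xi_a(Q^\sigma(t,u))G_a(t,u),\qquad
\alpha_a=\frac{L\nu_a\Phi_a}{(1-2\nu_a)w},\qquad
d_a=|U_a(t)-\alpha_a\psi_a(t)| .
\end{gather*}
We have $\xi_a(\Phi)=p_aw^2/(n_a\Phi_a)$ and $\kappa_a(t,t)=\xi_a(\Phi)(Y-y_a)$. Eq.~(\ref{nu}) gives
\begin{equation}
\alpha_a^2\,\xi_a(\Phi)=\frac{\nu_a\Phi_a}{1-\nu_a},\qquad
\frac{n_a\Phi_a}{\alpha_a}=\frac{k_aw}{\nu_a}.
\label{alpha}
\end{equation}
Since $\dot W_a=n_aU_a(t)\cdot\psi_a(t)$, expanding $d_a^2$ yields
\begin{align}
\dot W_a&=\frac{k_aw}2\Big[\frac{y_a}{\nu_a}+\frac{Y-y_a}{1-\nu_a}\Big]-\frac{n_ad_a^2}{2\alpha_a}\nonumber\\
&=2k_a\dot w+\frac{Lw}2\,p_a(y_a-\nu_aY)-\frac{n_ad_a^2}{2\alpha_a}.
\label{Wa}
\end{align}
The middle term cancels on summing over $a$. Both $w$ and $W=\sum_aW_a$ vanish at $\sigma=-1$, so
\begin{equation}
2Kw(\sigma)-W(\sigma)=\sum_an_a\int_{-1}^\sigma d\sigma'\,\frac{d_a^2}{2\alpha_a}\ \ge\ 0 .
\label{sum}
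\end{equation}
This sum rule holds at all times. Its inequality is a dynamical counterpart of the bound of ref.~\cite{HS}, and
the decomposition in $\sigma$ is inspired by the incremental algorithms of ref.~\cite{AMS}. We shall need the
remainder as well as its sign.

\vspace{0.5cm}

We evaluate (\ref{sum}) at $\sigma=t-\tau$, along one of the subsequences above. The difference
$D=C-Q^\sigma$ is supported on $[\sigma,\infty)^2$. There it solves the Volterra equation
\[
D_a=G_a\big[2\Gamma_a^{-1}\delta+\xi_a(C)-\xi_a(C-D)\big]G_a^T ,
\]
in which no earlier time appears. So $D$ converges to the solution of the same equation with $C,G$ replaced by $c,g$.

Measuring times from $\sigma$, that solution is $D_a(u,u')=c_a(|u-u'|)-c_a(u+u')$. To check it, note that
$f(|u-u'|)-f(u+u')$ has the double Laplace transform
$2[\omega'\hat f(\omega')-\omega\hat f(\omega)]/(\omega'^2-\omega^2)$. Applying this to $c_a$ and to $\xi_a(c)$
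reduces the equation to
\[
\hat g_a(\omega)-\hat g_a(\omega')=\hat g_a(\omega)\hat g_a(\omega')
\Big[\frac{\omega'-\omega}{\Gamma_a}+\hat\Sigma_a(\omega)-\hat\Sigma_a(\omega')\Big].
\]
This holds because $1/\hat g_a=\omega/\Gamma_a+z_a-\hat\Sigma_a$.

It follows that $\Phi\to c(2\tau)$ and
\[
W\to E-\sum_an_a\int_0^\tau du\,\big[\xi_a(c(u))-\xi_a(c(2\tau-u))\big]g_a(u).
\]
Suppose first that every $q_a>0$. Let $\tau\to\infty$, and write $w^2=\xi(q)$ and
\[
v_a\equiv\frac{1-q_a}{q_a}\equiv\frac{x_a\nu_a}{1-2\nu_a}.
\]
Then $W\to e+w^2+w^2\sum_ap_av_a$, while (\ref{plat}) reads
\begin{equation}
e+w^2=\frac{n_a}{p_av_a}-w^2v_a\qquad\mbox{for every }a.
\label{plat2}
\end{equation}
Averaging (\ref{plat2}) with the weights $p_a\nu_a$ gives
\begin{equation}
W\to\sum_a\Big[\frac{n_a\nu_a}{v_a}+w^2p_a(1-\nu_a)v_a\Big]
=w\sum_ak_a\Big(\frac L{wx_a}+\frac{wx_a}L\Big)\ \ge\ 2Kw .
\label{squeeze}
\end{equation}
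This is opposite to (\ref{sum}). (Opposing bounds were also the strategy of ref.~\cite{Se} for $T\to0$.)
Equality must hold, so all the $x_a$ equal $x=L/w$, which is eq.~(\ref{thr}).

Conversely, at any solution of (\ref{thr}) the right side of (\ref{plat2}) equals $L^2/x=xw^2$ for every $a$.
Hence $e=(x-1)\xi(q)$. In particular, $q^*$ and $e^*=(x^*-1)\xi(q^*)\le0$ solve (\ref{plat}).

It remains to exclude roots $x>1$ and plateaus with a vanishing component. In the first case $e>0$. In the second
case some $\xi_a(q)$ vanishes, so (\ref{plat}) gives $e\ge0$. Either way $e\ge e^*$.

We now use a comparison familiar from mode-coupling theory \cite{FV}. Let $\tau$ be a first time at which some $c_a$
reaches $q_a^*$. Since $c$ decreases, (\ref{mct}) gives
\begin{align*}
\Gamma_a^{-1}g_a(\tau)&\le1-[1-c_a(\tau)]\Big[1+\frac{p_a}{n_a}e+\xi_a(c(\tau))\Big]\\
&\le1-(1-q_a^*)\Big[1+\frac{p_a}{n_a}e^*+\xi_a(q^*)\Big]=0 .
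\end{align*}
This contradicts $g_a>0$, so there is no such time and $q_a\ge q_a^*$ for all $a$. Then every $q_a$ is positive and $x\le x^*$,
which rules out both cases.

All subsequences therefore have the same limit, with $q=q^*$ and $e=e^*$. This proves {\it i}.

\vspace{0.5cm}

We next treat widely separated times. Equality in (\ref{squeeze}) means that the remainder in (\ref{sum}), taken
at $\sigma=t-\tau$, tends to zero as $t\to\infty$ and then $\tau\to\infty$. Fix a small $w_0>0$, and let $o(1)$ refer
to this double limit at fixed $w_0$.

Consider the interval $I(t)=\{\sigma\le t-\tau:\ w(\sigma)\ge w_0\}$. On it $\Phi_a\ge2w_0^2/\beta^2$ and $\alpha_a$ is bounded.
Hence
\begin{equation}
\int_{I(t)}d\sigma\,d_a^2=o(1).
\label{small}
\end{equation}
We shall also use repeatedly that $\int d\sigma\,\dot Q_a(u,u)\le1$.

By (\ref{alpha}) and the triangle inequality,
\[
\frac{\Phi_a|y_a-\nu_aY|}{1-\nu_a}=\big|\,|U_a|^2-\alpha_a^2|\psi_a|^2\big|
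\le d_a\big(2\dot\Phi_a^{1/2}+d_a\big).
\]
So $\int_{I(t)}|y_a-\nu_aY|\,d\sigma=o(1)$. Now $y_a-\nu_aY$ is the derivative of $\ln(\Phi_a/w^{2\nu_a})$, and
$\Phi=q^*+o(1)$ at the upper end of $I(t)$. Thus
\begin{equation}
\Phi_a=q_a^*\,(w/w^*)^{2\nu_a}+o(1)\qquad\mbox{on }I(t).
\label{shape}
\end{equation}
For $\sigma$ below $I(t)$, monotonicity and the Cauchy--Schwarz inequality give, for every $t'$,
\begin{equation}
Q_a^\sigma(t,t')\le\epsilon_0+o(1),\qquad \epsilon_0=\max_a\,(w_0/w^*)^{\nu_a}.
\label{below}
\end{equation}

Result {\it iv} follows at once. Integrate (\ref{Wa}) over $I(t)$, and use $0\le W_a\le2Kw_0$ at its lower end.
Letting $w_0\to0$ gives $W_a(t-\tau)\to2k_aw^*$. In the integral that defines $W_a$, the times $u>t-\tau$ contribute
$n_a\xi_a(q^*)(1-q_a^*)=k_aw^*/(1-\nu_a)$. For earlier times $Q^\sigma=C$, so their contribution is
\[
k_aw^*\frac{1-2\nu_a}{1-\nu_a}=x^*p_a\nu_a\,\xi(q^*).
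\]
This equals $x^*n_a\int\xi_a(C)\,dC_a$ along $C_b=q_b^*\lambda^{\nu_b}$, as claimed.

To prove {\it ii} we show that no bounded window of $\sigma$ in the remote past contributes to $C$.
Fix $\tau_1$ and take $t'\le t-\tau$. For any $u$,
\[
\dot Q_a(t,u)=U_a(t)\cdot U_a(u)\le\alpha_a\int du'\,G_a(u,u')\kappa_a(t,u')+d_a\,\dot Q_a(u,u)^{1/2}.
\]
Let $P(u)$ be the integral of $\sum_a\dot Q_a(t,u)$ over those $\sigma\in I(t)$ with $\sigma\ge t'-\tau_1$.
It vanishes for $u<t'-\tau_1$. We know that $\kappa_a\le{\rm const}\sum_b\dot Q_b$ and that $G$ is bounded on the window.
So (\ref{small}) gives
\[
P(u)\le{\rm const}\int_{t'-\tau_1}^udu'\,P(u')+o(1),\qquad u\le t'.
\]
Gronwall's lemma yields $P(t')=o(1)$. Adding (\ref{below}) and letting $w_0\to0$,
\begin{equation}
C_a(t,t')-Q_a^{t'-\tau_1}(t,t')\to0\qquad\mbox{as }t-t'\to\infty,
\label{window}
\end{equation}
uniformly in $t'$. Choosing $\tau_1\ge t'+1$ proves {\it ii}. It also proves {\it iii} for bounded $t'$.

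\vspace{0.5cm}

Finally, let both $t'$ and $t-t'$ tend to infinity, and mark with a prime the quantities attached to $t'$. Put
$J=I(t)\cap I(t')$. By (\ref{below}), and by (\ref{window}) with $\tau_1=\tau$, the function
$\sigma\mapsto Q_a^\sigma(t,t')$ increases by at most $\epsilon_0+o(1)$ outside $J$. On $J$ define
\[
\gamma_a=\frac{Q_a^\sigma(t,t')}{(\Phi_a\Phi_a')^{1/2}}\in[0,1],\qquad
\rho_a=\frac{\dot Q_a(t,t')}{(\Phi_a\Phi_a')^{1/2}}\ge0,\qquad
\gamma^{(ab)}=\prod_c\gamma_c^{\,p_c-\delta_{ac}-\delta_{bc}} .
\]
The last is needed only when $p_b>\delta_{ab}$. We write $\simeq$ for equality up to $o(1)$ in $L^1(J)$.

Eq.~(\ref{small}), applied at both times, allows us to replace $U_a(t)\cdot U_a(t')$ by
$\alpha_a\alpha_a'\kappa_a(t,t')$. Because $\xi_{ab}$ is a monomial,
\[
\xi_{ab}(Q^\sigma(t,t'))=(p_b-\delta_{ab})\,\gamma^{(ab)}
\Big[\frac{\xi_a(\Phi)\xi_a(\Phi')}{\Phi_b\Phi_b'}\Big]^{1/2}.
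\]
With (\ref{alpha}) this gives
\begin{equation}
(1-\nu_a)\rho_a\simeq\nu_a\sum_b(p_b-\delta_{ab})\,\gamma^{(ab)}\rho_b .
\label{rho}
\end{equation}
Multiply by $p_a$ and sum, using $\sum_ap_a\nu_a(p_b-\delta_{ab})=p_b(1-\nu_b)$. The result is
\[
\sum_{a,b}p_a\nu_a(p_b-\delta_{ab})\big(1-\gamma^{(ab)}\big)\rho_b\simeq0 .
\]
All terms are nonnegative, so each is $\simeq0$. We may therefore set $\gamma^{(ab)}=1$ in (\ref{rho}), which then reads
$\rho_a\simeq\nu_a\sum_bp_b\rho_b$. Since $\sum_ap_a\ge3$, each $\gamma_c$ is a factor of some $\gamma^{(ab)}$. Hence
\begin{equation}
\int_Jd\sigma\,(1-\gamma_c)\,\dot Q_a(t,t')=o(1)\qquad\mbox{for all }a,c .
\label{par}
\end{equation}
In words, the overlap of one species can grow with $\sigma$ only while the two configurations are parallel in all species.

Fix $\delta>0$, choose $w_0$ so that $\epsilon_0<\delta/4$, and suppose $C_a(t,t')\ge\delta$. The set of $\sigma\in J$ with
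$Q_a^\sigma\ge C_a-\delta$ then has weight at least $\delta/2$ under $\dot Q_a\,d\sigma$. By (\ref{par}) it contains a point at which
every $\gamma_c=1-o(1)$. At that point (\ref{shape}) gives $Q_c^\sigma=q_c^*\lambda^{\nu_c}+o(1)$ for all $c$, with
$\lambda=ww'/w^{*2}$. Therefore
\[
C_a\le q_a^*\lambda^{\nu_a}+\delta+o(1),\qquad C_b\ge q_b^*\lambda^{\nu_b}-o(1).
\]
If $C_a<\delta$, the same inequalities hold with $\lambda=0$. Letting $\delta\to0$ and exchanging $a$ and $b$ proves {\it iii}.

\vspace{0.5cm}

These results can be summarized by an explicit solution of the slow equations, which generalizes that of ref.~\cite{CK}.
For an increasing clock $\ell(t)$ with $\ell(0)=0$, it is
\begin{equation}
C_a(t,t')=q_a^*\lambda^{\nu_a},\qquad G_a=x^*\partial_{t'}C_a,\qquad\lambda=\ell(t')/\ell(t).
\label{slow}
\end{equation}
To verify it, drop the time derivative in (\ref{eqC}) and integrate over the fast parts. The equation becomes
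\[
\frac{q_a^*\lambda^{\nu_a}}{1-q_a^*}=\xi_a(q^*)\Big[(1-q_a^*+x^*q_a^*)\lambda^{1-\nu_a}
+x^*q_a^*\frac{1-\nu_a}{1-2\nu_a}\big(\lambda^{\nu_a}-\lambda^{1-\nu_a}\big)\Big].
\]
The coefficients of both powers match by (\ref{nu}) and (\ref{thr}). The slow response equation is the $t'$-derivative of this one.
The plateau is marginal: the nonnegative matrix $(1-q_a^*)^2\xi_{ab}(q^*)$ has eigenvalue one, with positive eigenvector $\nu_bq_b^*$.

As an example, take $(p_1,p_2)=(1,2)$ and $(n_1,n_2)=(1/11,10/11)$. Then $L^2=4/33$, $(\nu_1,\nu_2)=(1/4,3/8)$ and
$T_d=\sqrt{11}/5$. At every $0<T\le T_d$ the aging correlations obey $C_2/q_2^*=(C_1/q_1^*)^{3/2}$, however different the two
mobilities may be.

We have proved that the quench selects the energy, the plateaus, the ratios of the exponents and the integrated value of $x^*$
that appear in (\ref{slow}). We have not proved that $G_a=x^*\partial_{t'}C_a$ holds pointwise, nor that $\lambda$ factorizes as
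$\ell(t')/\ell(t)$, and the clock itself is left undetermined. The argument also stops at $T_d$. The bounds (\ref{sum}) and
(\ref{squeeze}) meet because the covariance is a monomial, so mixed models will require a further idea.

\begin{thebibliography}{99}
\bibitem{CK} L. F. Cugliandolo and J. Kurchan, Phys. Rev. Lett. {\bf 71}, 173 (1993).
\bibitem{BDG} G. Ben Arous, A. Dembo and A. Guionnet, Probab. Theory Relat. Fields {\bf 136}, 619 (2006).
\bibitem{DGM} A. Dembo, A. Guionnet and C. Mazza, J. Stat. Phys. {\bf 128}, 847 (2007).
\bibitem{Se} M. Sellke, {\it The threshold energy of low temperature Langevin dynamics for pure spherical spin glasses}, arXiv:2305.07956.
\bibitem{HS} B. Huang and M. Sellke, {\it Algorithmic threshold for multi-species spherical spin glasses}, arXiv:2303.12172.
\bibitem{FFR} G. Folena, S. Franz and F. Ricci-Tersenghi, Phys. Rev. X {\bf 10}, 031045 (2020).
\bibitem{LCLR} J. Lang, V. Citro, L. Leuzzi and F. Ricci-Tersenghi, {\it Aging phase diagram and exact asymptotic energies of mixed spherical spin glasses}, arXiv:2608.20623.
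\bibitem{CC} R. Cipolloni and L. F. Cugliandolo, {\it Coupling spherical $p$-spin systems}, arXiv:2609.17522.
\bibitem{McK} B. McKenna, {\it Complexity of bipartite spherical spin glasses}, arXiv:2105.05043.
\bibitem{CDK} L. F. Cugliandolo, D. S. Dean and J. Kurchan, Phys. Rev. Lett. {\bf 79}, 2168 (1997).
\bibitem{clones} L. F. Cugliandolo and D. S. Dean, J. Phys. A {\bf 28}, 4213 (1995); A. Barrat, R. Burioni and M. M\'ezard, J. Phys. A {\bf 29}, 1311 (1996).
\bibitem{AMS} A. El Alaoui, A. Montanari and M. Sellke, Ann. Probab. {\bf 49}, 2922 (2021).
\bibitem{FV} T. Franosch and Th. Voigtmann, J. Stat. Phys. {\bf 109}, 237 (2002).
\end{thebibliography}

\end{document}
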